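\documentclass{amsart}

\newtheorem{conj}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}

\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\E{{\bf E}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\tr}{{\rm tr}\,}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}
\parindent0 in
\parskip 1 em
\title{On the Pedersen Conjecture and the Comass in Integral Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section{Introduction}

Let $\xi$ be a smooth unit vector field on the unit sphere $S^n$. The graph of $\xi$ lies in the unit tangent bundle $V$, which carries the Sasaki metric. The volume of $\xi$ is defined to be the volume of its graph:
\[
\vol(\xi)=\int_{S^n}\sqrt{\det\left(I+(\nabla\xi)^T\nabla\xi\right)}.
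\]
We regard $V$ as the Stiefel manifold of $(n+1)\times 2$ matrices $A=(x,x')$ with orthonormal columns. For a nonzero vector $y$, let $R_y$ be the reflection in $y^\perp$. The {\sl Pontryagin cycle} with vertex $A_0=(x_0,x_0')$ is
\[
P(A_0)=\{R_yA_0\mid y\in S^n\}=\{A\in V\mid {\rm rank}\,(A-A_0)\leq 1\}.
\]
It consists of the fibre over $x_0$ and the graph of the field $x\mapsto R_{x-x_0}x_0'$, which is singular only at $x_0$. Its volume is
\[
v_n=4^{n-1}\binom{2n-2}{n-1}^{-1}\vol(S^n).
\]

Gluck and Ziller~\cite{gz} asked for the unit vector fields of least volume on an odd dimensional sphere. In 1993, Pedersen~\cite{ped} proposed the following answer:

\begin{conj}\label{cped}
Let $n\geq 5$ be odd. Then the infimum of $\vol(\xi)$ over smooth unit vector fields on $S^n$ is $v_n$, and only the singular field above achieves this value.
\end{conj}

Dimension three is exceptional. By means of a calibration, the following was shown in~\cite{gz}.

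\begin{theorem*}
On $S^3$, the unit vector fields of least volume are exactly the Hopf fields.
\end{theorem*}

Johnson~\cite{john} found that the Hopf fields on $S^5$ are unstable. Brito, Chac\'on and Naveira~\cite{bcn} proved the lower bound
\begin{equation}\label{bcn}
\vol(\xi)\geq \pi\,\vol(S^{n-1})=4^l\binom{2l}{l}^{-1}\vol(S^n),\qquad n=2l+1,
\end{equation}
and Matuzas~\cite{mat} recently showed that the infimum lies strictly above it when $l\geq2$. On $S^5$, in units of $\vol(S^5)$, the bound~\eqref{bcn} is $8/3$, the conjectured value is $128/35$, and the Hopf fields have volume $4$. Borrelli and Gil-Medrano~\cite{bg} solved the corresponding problem for singular fields on $S^2$. To our knowledge, the infimum has not been determined on any odd sphere of dimension greater than three.

In this paper we prove Conjecture~\ref{cped} in every dimension. Our starting point is the paper of Choi and Lu~\cite{cl}. They compared the DDVV inequality, since proved by Lu~\cite{lu} and by Ge and Tang~\cite{gt}, with the comass problem for the first Pontryagin form~\cite{gmm}. Both are extremal problems for several matrices, to be simplified by their invariance groups, and the second one serves to find cycles of least volume. We show that Conjecture~\ref{cped} is governed by a third problem of this kind.

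Put $m=n-1$. For a skew-symmetric matrix let $|\eta|^2=\frac12\tr\eta^T\eta$, and let $y\wedge z$ denote the matrix $zy^T-yz^T$, so that $\langle\eta,y\wedge z\rangle=\langle\eta y,z\rangle$. Let $T$ be the space of skew-symmetric matrices on $\R^2\oplus\R^m$ of the form
\[
\eta=\begin{pmatrix}\theta J&-B^T\\ B&0\end{pmatrix},\qquad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\]
where $\theta\in\R$ and $B$ is an $m\times 2$ matrix. For an $m$-plane $\nu\subset T$ with orthonormal basis $\eta_1,\cdots,\eta_m$, set
\[
W(y)=\eta_1y\wedge\cdots\wedge\eta_my,\qquad F(\nu)=\E\,|W(y)|,
\]
where $\E$ is the mean over $y\in S^{m+1}$. We call $\nu$ {\sl standard} if
\[
\nu=\{e\wedge z\mid z\perp e,\ z\perp v\}
\]
for orthonormal vectors $e\in\R^2$ and $v\in\R^{m+2}$. All standard planes give the same value $\Lambda$ of $F$. We write $Q(m)$ for the assertion that
\[
F(\nu)\leq\Lambda\quad\text{for all $m$-planes }\nu\subset T,
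\]
with equality only for standard planes.

Our results are as follows.

\begin{theorem}\label{thm1}
Let $n\geq 5$ be odd. Then every smooth unit vector field on $S^n$ satisfies $\vol(\xi)>v_n$, and $\inf_\xi\vol(\xi)=v_n$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $n\geq 5$, of either parity. The cycles of least mass in the nonzero class of $H_n(V;\Z_2)$ are exactly the Pontryagin cycles.
\end{theorem}

\begin{theorem}\label{thm3}
$Q(m)$ is true for every $m\geq 4$.
\end{theorem}

Theorem~\ref{thm2} gives the uniqueness part of the conjecture, among all cycles in the class of a vector field. We deduce Theorems~\ref{thm1} and~\ref{thm2} from Theorem~\ref{thm3} by a Crofton formula. The use of such formulas to prove minimality modulo $2$ is classical for linear subspaces of projective space, and was developed for homogeneous spaces by L\^e~\cite{le}. What is new here is the family of cycles to be counted and the inequality $Q(m)$.

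\section{Comass and the Crofton formula}

The comass of an $n$-form is its largest value on unit $n$-planes. A closed form of comass one is a calibration, and a cycle on which it restricts to the volume form has least mass in its real homology class~\cite{hl}. This method cannot settle Conjecture~\ref{cped}.

\begin{remark}
Let $n$ be odd. The cycle
\[
\{(\cos\phi\,x_0+\sin\phi\,u,\,-\sin\phi\,x_0+\cos\phi\,u)\mid 0\leq\phi\leq2\pi,\ u\in S^n\cap x_0^\perp\}
\]
has degree $2$ over $S^n$, so it is homologous to twice a Pontryagin cycle. Its volume is $2\pi\,\vol(S^{n-1})<2v_n$. Hence no closed form calibrates a Pontryagin cycle.
\end{remark}

We therefore replace the form by the density $F$. In this language, $Q(m)$ says that the comass of $F$ is $\Lambda$.

For $A\in V$, let $T_A$ be the space of skew-symmetric matrices which vanish, as bilinear forms, on the orthogonal complement of the columns of $A$. The map $\eta\mapsto\eta A$ is an isometry from $T_A$ to the tangent space of $V$ at $A$. For an arbitrary skew-symmetric $\zeta$, the vector $\zeta A$ corresponds to the orthogonal projection of $\zeta$ to $T_A$. The group $O(m+2)$ acts transitively on $V$ by isometries, and $T_A=T$ when $A=(e_1,e_2)$. Since $\dim V=n+m$, the normal space $\nu_A$ of an $n$ dimensional submanifold is an $m$-plane in $T_A$, and $F(\nu_A)$ makes sense.

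For a standard plane, take $\eta_i=e\wedge z_i$. Then the vectors $\eta_iy=\langle y,e\rangle z_i-\langle y,z_i\rangle e$ are orthogonal to $y$ and $v$. Comparing coefficients of $e\wedge v$, we get
\begin{equation}\label{std}
*W(y)=\pm\langle y,e\rangle^{m-1}\,y\wedge v.
\end{equation}
Writing $\langle y,v\rangle=\sin\psi$ and integrating, we obtain
\begin{equation}\label{Lambda}
\Lambda=c\,\E\,|\langle y,e\rangle|^{m-1},\qquad
c=\frac{\int_0^{\pi/2}\cos^{2m}\psi\,d\psi}{\int_0^{\pi/2}\cos^{2m-1}\psi\,d\psi}.
\end{equation}

For $A\in V$ and $w\in S^n$, let $C(A,w)$ be the $m$-cycle modulo $2$ given by the map
\[
\R P(w^\perp)\to V,\qquad [y]\mapsto R_yA.
\]
For $\Sigma\subset V$, let $N_\Sigma(A,w)$ be the number of $[y]\in\R P(w^\perp)$ with $R_yA\in\Sigma$.

\begin{prop}\label{crofton}
There is a constant $K>0$, depending only on $m$, such that for every $n$ dimensional submanifold $\Sigma\subset V$, the mean of $N_\Sigma$ over $V\times S^n$ is
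\[
K\int_\Sigma F(\nu_A)\,dA.
\]
A set of $n$ dimensional measure zero is disjoint from almost every $C(A,w)$.
\end{prop}

{\bf Proof.} Fix $w$ and consider the map of equidimensional manifolds
\[
\Phi_w:\Sigma\times\R P(w^\perp)\to V,\qquad \Phi_w(A',[y])=R_yA'.
\]
The number of preimages of $A$ is $N_\Sigma(A,w)$. The variation $\dot y=z$ of a unit vector $y$ gives $R_y\dot R_y=-2\,y\wedge z$. Thus $R_y\circ d\Phi_w$ is the inclusion on the tangent space of $\Sigma$, and sends $z$ to $-2(y\wedge z)A'$. Let $z_j$ be an orthonormal basis of $\{y,w\}^\perp$ and $\eta_i$ one of $\nu_{A'}$. The Jacobian of $\Phi_w$ is
\begin{equation}\label{jac}
2^m\left|\det\langle\eta_i,y\wedge z_j\rangle\right|=2^m\left|\det(\eta_1y,\cdots,\eta_my,y,w)\right|.
\end{equation}
Since $W(y)$ is an $m$-vector in the $(m+1)$ dimensional space $y^\perp$, the mean of~\eqref{jac} over unit vectors $w\perp y$ is a constant times $|W(y)|$. Now apply the area formula and integrate in $w$. The last assertion holds because $\Phi_w$ is the restriction of a Lipschitz map on $V\times\R P(w^\perp)$.

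\qed

By the Gysin sequence, $H_n(V;\Z_2)=\Z_2$. The nonzero class is the one having intersection number $1$ with a fibre of $V\to S^n$. It contains the Pontryagin cycles and the graph of every unit vector field.

\begin{lemma}\label{meet}
Every $C(A,w)$ meets the support of every cycle in the nonzero class.
\end{lemma}

{\bf Proof.} The cycles $C(A,w)$ are all homologous, because $V\times S^n$ is connected. If $A=(x,x')$ and $w=x$, the map is $[y]\mapsto(x,R_yx')$. It covers the fibre over $x$ with degree $1$ modulo $2$. So the intersection number in question is $1$.

\qed

\begin{lemma}\label{pont}
The set $\Sigma=P(A_0)\setminus\{A_0\}$ is a connected submanifold of volume $v_n$. Its normal spaces are standard, and
\begin{equation}\label{norm}
K\Lambda\,v_n=1.
\end{equation}
\end{lemma}

{\bf Proof.} For a unit vector $v$ let $\rho=|A_0^Tv|$. Since $A_0-R_vA_0=2v(A_0^Tv)^T$, the map $[v]\mapsto A=R_vA_0$ is a homeomorphism from $\{\rho>0\}=\R P^n\setminus\R P^{n-2}$ onto $\Sigma$. Its differential sends $z\perp v$ to $\pm2(v\wedge z)A$.

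Choose an orthonormal basis $e',e$ of the column space of $A$, and a unit vector $u$ orthogonal to it, with $v=\rho e'+\sqrt{1-\rho^2}\,u$. Let $z$ run through $e$, the vector $\rho u-\sqrt{1-\rho^2}\,e'$, and an orthonormal basis of $\{e,e',u\}^\perp$. The projections of $v\wedge z$ to $T_A$ are $v\wedge e$, $e'\wedge u$, and $\rho\,e'\wedge z$, respectively. They are mutually orthogonal, so the map is an immersion with Jacobian $2^n\rho^{m-1}$. The normal space is $\{e\wedge z\mid z\perp e,v\}$, which is standard. Moreover
\[
\frac{\vol(\Sigma)}{\vol(S^n)}=2^m\,\E\rho^{m-1}
=2^m\,\frac{\Gamma(\frac{m+1}2)\Gamma(\frac m2+1)}{\Gamma(m+\frac12)}=4^m\binom{2m}{m}^{-1}.
\]

For almost every $(A,w)$, the columns of $A-A_0$ span a plane $\Pi$ which is not orthogonal to $w$. If $R_yA=R_vA_0$, then $\Pi={\rm span}\{y,v\}$, so $[y]$ is the line $\Pi\cap w^\perp$. Hence $N_\Sigma\leq1$ almost everywhere. By Lemma~\ref{meet} and Proposition~\ref{crofton}, $N_\Sigma=1$ almost everywhere, and~\eqref{norm} follows.

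\qed

\section{Invariance}

Let $\nu\subset T$ be an $m$-plane, and let $\theta_i,B_i$ be the blocks of $\eta_i$. The number $F(\nu)$ is unchanged by an orthogonal change of the basis $\eta_i$, and by conjugation with $O(2)\times O(m)$. Using the first of these, we assume from now on that
\[
\theta_1=\cdots=\theta_{m-1}=0.
\]
Define quadratic forms on $\R^2$ by
\begin{equation}\label{defp}
p_0(a)=\frac1{m-1}\sum_{i=1}^{m-1}|B_ia|^2,\qquad
p(a)=\frac1m\Big(\sum_{i=1}^m|B_ia|^2+\theta_m^2\,p_0(a)\Big).
\end{equation}
Since $\theta_i^2+|B_i|^2=1$, both forms have trace $1$. The form $p$ depends only on $\nu$, and it does so continuously. Let
\[
\Delta=\det p\in[0,1/4].
\]

\begin{prop}\label{zero}
If $\Delta=0$, then $\nu$ is standard.
\end{prop}

{\bf Proof.} Let $e,e'$ be an orthonormal basis of $\R^2$ with $p(e')=0$. Then $B_ie'=0$ for all $i$. So $\nu$ is a hyperplane in $e\wedge\R^{m+2}$, which means that it is standard.

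\qed

In the next three sections we prove the following quantitative statement.

\begin{theorem}\label{thm4}
For each $m\geq4$ there is an $\epsilon_m>0$ such that
\[
F(\nu)\leq(1-\epsilon_m\Delta)\Lambda
\]
for all $m$-planes $\nu\subset T$.
\end{theorem}

By Proposition~\ref{zero}, this implies Theorem~\ref{thm3}.

For $a\in\R^2$, let $X=X(a)$ be the $m\times m$ matrix with columns $B_1a,\cdots,B_ma$, and put
\[
Y=X(Ja),\qquad D=\det X,\qquad \theta=(\theta_1,\cdots,\theta_m)^T.
\]
The orthonormality of the $\eta_i$ says that
\begin{equation}\label{on}
X^TX+Y^TY+\theta\theta^T=I\qquad\text{for }|a|=1.
\end{equation}
Both sides of the inequality in Theorem~\ref{thm4} are continuous in $\nu$. We may therefore assume that $\Delta>0$ and that the binary form $D$ is not identically zero.

By a rotation of $\R^2$ we may also assume that, for $a=(\cos\phi,\sin\phi)$,
\[
p=\tfrac12(1+\kappa\cos2\phi),\qquad \kappa^2=1-4\Delta,\quad\kappa\geq0.
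\]
Note that $\Delta\leq p\leq1$. For real $j$, put
\[
I_j=\int_0^\pi p^j\,d\phi,
\]
and for $j\geq0$ let $I_j^0=\int_0^\pi|\cos\phi|^{2j}d\phi$ be its value at $\Delta=0$. We have $p'^2=4(p-p^2-\Delta)$ and $p''=2-4p$. Integrating $(p^{j-1}p')'$ therefore gives
\begin{equation}\label{rec}
2jI_j=(2j-1)I_{j-1}-2(j-1)\Delta I_{j-2}.
\end{equation}

\section{Reduction to one variable}

For a standard plane, $*W=\pm y\wedge U$ with $U=\langle y,e\rangle^{m-1}v$. The length of $W$ depends on $v$, but the length of $U$ does not. We construct such a field $U$ for every $\nu$, compare $\E|W|$ with $\E|U|$ by an integration by parts, and then estimate $|U|$.

Write $y=(a,u)\in\R^2\oplus\R^m$. Where $D(a)\neq0$, let
\[
S=X^{-T}Y^T,\qquad t=\frac1m\tr S,\qquad S_0=S-tI,
\]
and define
\begin{equation}\label{defU}
U(y)=\Big(\frac1mJ\nabla D,\ \ \frac{D}{|a|^2}S_0u-DX^{-T}\theta\Big),\qquad
h(a)=\frac{\det\nabla^2D}{m^2(m-1)}.
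\end{equation}
The entries of $DS_0$ and $DX^{-T}$ are forms in $a$ of degrees $m$ and $m-1$. As $m\geq4$, it follows that $U$ is a $C^1$ vector field on $\R^{m+2}$, homogeneous of degree $m-1$.

\begin{lemma}\label{lemU}
We have
\[
*W=\pm\,y\wedge U,\qquad {\rm div}\,U=0,\qquad \nabla_UU=-h\,y.
\]
Furthermore, if $|a|=1$ and $D(a)\neq0$, then
\begin{equation}\label{hS}
\frac1mJ\nabla D=D\,(Ja-ta),\qquad h=-\frac{D^2}m\tr S_0^2.
\end{equation}
\end{lemma}

{\bf Proof.} By continuity we may work where $D(a)\neq0$. The derivatives of $D$ along $a$ and $Ja$ are $mD$ and $mtD$. This gives $\frac1mJ\nabla D=D|a|^{-2}(Ja-ta)$, and so
\[
U=\frac{D}{|a|^2}(y'-ty),\qquad y'=(Ja,\ Su-|a|^2X^{-T}\theta).
\]
Since $\eta_iy=(\theta_iJa-B_i^Tu,\,B_ia)$, the numbers $\langle\eta_iy,y'\rangle$ are the components of
\[
|a|^2\theta-Y^Tu+X^T(Su-|a|^2X^{-T}\theta)=0.
\]
Thus $y$ and $U$ are orthogonal to the independent vectors $\eta_iy$, and $*W$ is proportional to $y\wedge U$. The coefficients of $e_1\wedge e_2$ in these two bivectors are $\pm D$ and $D$, which proves the first identity. The second holds because $J\nabla D$ is divergence free and $\tr S_0=0$.

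Let $\ell={\rm span}\{y,U(y)\}$. Every $\eta_i$ vanishes on $\ell$ as a bilinear form. So for $\tilde y\in\ell$ near $y$, the plane orthogonal to all $\eta_i\tilde y$ is again $\ell$, and $U(\tilde y)\in\ell$. It follows that $\nabla_UU\in\ell$. Let $H=\nabla^2D$. Using $Ha=(m-1)\nabla D$ and $JHJH=-(\det H)I$, we find that the $\R^2$-component of $\nabla_UU$ is
\[
m^{-2}JHJ\nabla D=-ha.
\]
Since $\ell$ projects isomorphically to $\R^2$, we get $\nabla_UU=-hy$.

Finally, for $|a|=1$ the entries of $H$ in the basis $a,Ja$ are
\[
H_{11}=m(m-1)D,\quad H_{12}=m(m-1)tD,\quad H_{22}=D\left(m^2t^2-\tr S^2\right).
\]
Hence $\det H=-m(m-1)D^2\tr S_0^2$.

\qed

\begin{lemma}\label{parts}
Let $c$ be the constant in~\eqref{Lambda}, and $h_+=\max(h,0)$. Then $1-c<\frac1{4m}$, and
\begin{equation}\label{ibp}
\E|W|\leq c\,\E|U|+(1-c)\,\E\frac{h_+}{|U|}.
\end{equation}
\end{lemma}

{\bf Proof.} For $|\psi|<\pi/2$ define
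\[
g(\psi)=\cos^{-2m}\psi\int_0^\psi(\cos s-c)\cos^{2m-1}s\,ds,\qquad \gamma(\psi)=g'(\psi)\cos\psi.
\]
Then $g$ is odd, $\gamma$ is even, and
\begin{equation}\label{ode}
\gamma=\cos\psi-c+2m\,g\sin\psi.
\end{equation}
We claim that $g$ is bounded and that $0\leq\gamma\leq1-c$. It suffices to consider $\psi>0$.

By the definition of $c$,
\[
g\cos^{2m}\psi=\int_\psi^{\pi/2}\frac{c-\cos s}{\sin s}\,\cos^{2m-1}s\,\sin s\,ds.
\]
The fraction is increasing in $s$. Hence $2mg\sin\psi\geq c-\cos\psi$, that is, $\gamma\geq0$.

Next let $f=\left(\frac1{2m}\tan\frac\psi2-g\right)\cos^{2m}\psi$. This function vanishes at $0$ and at $\pi/2$, and
\[
f'=\left(\frac{\cos\psi}{2m(1+\cos\psi)}-(1-c)\right)\cos^{2m-1}\psi.
\]
The first factor is strictly decreasing, so it must be first positive and then negative. This shows that $1-c<\frac1{4m}$ and that $f\geq0$. By~\eqref{ode}, $\gamma\leq\cos\psi-c+\sin\psi\tan\frac\psi2=1-c$. The two estimates also show that $g$ is bounded, and the claim is proved.

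On the unit sphere let $U^\top=U-\langle y,U\rangle y$, so that $|U^\top|=|W|$. Where $U^\top\neq0$, define $\psi$ by $\langle y,U\rangle=|U|\sin\psi$. Then $|W|=|U|\cos\psi$. By Lemma~\ref{lemU} and homogeneity,
\[
{\rm div}_{S^{m+1}}U^\top=-2m|U|\sin\psi,\qquad
\nabla_{U^\top}\psi=\Big(|U|-\frac h{|U|}\Big)\cos\psi.
\]
Together with~\eqref{ode}, this gives
\[
{\rm div}_{S^{m+1}}\left(g(\psi)U^\top\right)=|W|-c|U|-\gamma(\psi)\frac h{|U|}.
\]
The quantities $g$, $\gamma$ and $|U||\nabla\psi|$ are bounded. Hence the field $g(\psi)U^\top$, extended by zero, is Lipschitz on the sphere. The set $\{U^\top=0\}$ lies in the null set $\{D=0\}$. Integrating the last identity proves~\eqref{ibp}.

\qed

For $|a|=1$ and $D(a)\neq0$, put
\[
b=\frac1mD^2|S_0|^2,\qquad q=D^2(1+t^2)+b+D^2|X^{-T}\theta|^2.
\]
Here and below, the norm of an $m\times m$ matrix is the Frobenius norm, and $\sigma_l$ is the $l$-th elementary symmetric function.

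\begin{lemma}\label{matrix}
For each such $a$ there are numbers $\lambda_1\geq\cdots\geq\lambda_m\geq0$ with sum $m$ such that, with $L=\sigma_{m-1}(\lambda)/m$,
\begin{align*}
q&\leq p^{m-1}L,\\
b&\leq\Delta\,p^{m-2}\lambda_1\cdots\lambda_{m-1},\\
h&\leq|D|\,\Delta\,p^{(m-4)/2}\sqrt{\lambda_1\cdots\lambda_{m-2}}.
\end{align*}
Moreover $L\leq1$.
\end{lemma}

{\bf Proof.} Let $G=X^TX$ and let $G_0$ be its upper left $(m-1)\times(m-1)$ block, so that $\tr G_0=(m-1)p_0$. Let $\hat G$ be obtained by adding $\theta_m^2p_0$ to the $(m,m)$ entry of $G$. Then $\tr\hat G=mp$. We define $\lambda_i$ by letting $p\lambda_i$ be the eigenvalues of $\hat G$. Maclaurin's inequality gives $L\leq1$.

By~\eqref{on}, $|S|^2=\tr G^{-1}-m-\theta^TG^{-1}\theta$. Since $q=D^2(1+|S|^2/m+\theta^TG^{-1}\theta)$, we get
\[
mq=\sigma_{m-1}(G)+(m-1)\theta_m^2\det G_0.
\]
By the inequality of arithmetic and harmonic means, $(m-1)\det G_0\leq p_0\,\sigma_{m-2}(G_0)$. Therefore
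\[
mq\leq\sigma_{m-1}(G)+\theta_m^2p_0\,\sigma_{m-2}(G_0)=\sigma_{m-1}(\hat G),
\]
which is the first estimate.

The minimum of $p(Ja-sa)$ over $s\in\R$ is $\Delta/p(a)$. Let $s$ be the minimizer, and put $Z=Y-sX=X(Ja-sa)$. By~\eqref{defp},
\[
|Z|^2\leq m\Delta/p.
\]
Multiplying $X$ and $Y$ on the left and right by fixed orthogonal matrices only conjugates $S$. So we may assume that $X={\rm diag}(x_1,\cdots,x_m)$ with $x_1\geq\cdots\geq x_m>0$. Then $x_i^2\leq p\lambda_i$, because $G\leq\hat G$. The $(i,j)$ entry of $S-sI$ is $Z_{ji}/x_i$. Hence
\[
b\leq\frac{D^2}m|S-sI|^2=\frac1m\sum_{i,j}Z_{ji}^2\prod_{l\neq i}x_l^2\leq\frac\Delta p\,(x_1\cdots x_{m-1})^2.
\]
In~\eqref{hS} the diagonal entries of $S_0$ make a nonpositive contribution to $h$. Thus
\[
\frac h{|D|}\leq\frac1m\sum_{i\neq j}|Z_{ij}Z_{ji}|\prod_{l\neq i,j}x_l\leq\frac\Delta p\,x_1\cdots x_{m-2}.
\]
The other two estimates follow.

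\qed

\begin{prop}\label{reduce}
Put
\[
j=\frac{m-1}2,\qquad k=\frac{1-c}c\cdot\frac{2m-1}{m-1},\qquad
\alpha=\frac{\Delta}{(m-1)p},\qquad\beta=\frac{k\Delta}{p^{3/2}}.
\]
Then
\begin{equation}\label{main1}
I_j^0\,\frac{F(\nu)}\Lambda\leq\int_0^\pi p^j\left(\sqrt{L+\alpha\lambda_1\cdots\lambda_{m-1}}+\beta\sqrt{\lambda_1\cdots\lambda_{m-2}}\right)d\phi.
\end{equation}
If $m=4$, we also have, with $\mu=35\sqrt2/48$,
\begin{equation}\label{main2}
I_{3/2}^0\,\frac{F(\nu)}\Lambda\leq\int_0^\pi p^{3/2}\left(\mu\sqrt L+\beta\sqrt{\lambda_1\lambda_2}\right)d\phi.
\end{equation}
\end{prop}

{\bf Proof.} Write $y=(ra,\sqrt{1-r^2}\,\omega)$ with $a\in S^1$ and $\omega\in S^{m-1}$. The three variables are independent, and $r$ has density proportional to $r(1-r^2)^{m/2-1}$. Let $\E'$ be the mean with respect to the probability density proportional to $r^m(1-r^2)^{m/2-1}$ on $[0,1]$. Beta integrals give
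\begin{equation}\label{beta}
\E'r^{-2}=\frac{2m-1}{m-1},\qquad \E'r^{-1}=2\,\E'r.
\end{equation}
Let $M=\pi^{-1}\E\,r^{m-1}$. By~\eqref{Lambda}, $\Lambda=cMI_j^0$.

By~\eqref{defU} and~\eqref{hS}, the mean of $|U|^2$ over $\omega$ is $r^{2m-2}(q+(r^{-2}-2)b)$. Hence
\[
\E|U|\leq M\int_0^\pi\E'\sqrt{q+(r^{-2}-2)b}\ d\phi.
\]
We estimate the integrand by the Cauchy--Schwarz inequality in two ways, using~\eqref{beta}. First, it is at most $\sqrt{q+b/(m-1)}$. Second, it is at most
\[
\left(\E'r^{-1}\right)^{1/2}\left(\E'\left[rq+(r^{-1}-2r)b\right]\right)^{1/2}=\sqrt2\,(\E'r)\sqrt q,
\]
and $\E'r=35/48$ when $m=4$.

Next, $|U(y)|\geq r^{m-1}|D(a)|$ by~\eqref{hS}, and $h(ra)=r^{2m-4}h(a)$. Thus
\[
\E\frac{h_+}{|U|}\leq M\,\frac{2m-1}{m-1}\int_0^\pi\frac{h_+}{|D|}\,d\phi.
\]
We insert these estimates in~\eqref{ibp} and apply Lemma~\ref{matrix}.

\qed

\section{Proof of $Q(m)$ for $m\geq5$}

Here crude bounds are enough. Since $\sum\lambda_i=m$,
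\[
\lambda_1\cdots\lambda_{m-1}\leq\Big(\frac m{m-1}\Big)^{m-1}<2.72,\qquad
\sqrt{\lambda_1\cdots\lambda_{m-2}}\leq\Big(\frac m{m-2}\Big)^{\frac{m-2}2}<2.72.
\]
By Lemma~\ref{parts}, $k<\frac{2m-1}{(4m-1)(m-1)}$. Using $L\leq1$ and $\sqrt{1+x}\leq1+x/2$ in~\eqref{main1}, we obtain
\[
I_j^0\,\frac{F(\nu)}\Lambda\leq I_j+\Delta\left(K_1I_{j-1}+K_2I_{j-3/2}\right),
\]
where
\[
K_1=\frac{1.36}{m-1},\qquad K_2=\frac{2.72\,(2m-1)}{(4m-1)(m-1)}.
\]
The function $p$ is a convex combination of $\cos^2\phi$ and $\sin^2\phi$, and $j-1\geq1$. So Jensen's inequality gives $I_{j-1}\leq I_{j-1}^0$. Since $2jI_j^0=(2j-1)I^0_{j-1}$, it follows from~\eqref{rec} that
\[
I_j\leq I_j^0-\frac{m-3}{m-1}\,\Delta I_{j-2}.
\]

If $m\geq6$, then $K_1+K_2<0.54$ and $\frac{m-3}{m-1}\geq0.6$. Also $I_{j-1}\leq I_{j-3/2}\leq I_{j-2}$, because $p\leq1$.

If $m=5$, then $j=2$, $I_0=\pi$, $I_1=\pi/2$ and $I_{1/2}\leq\pi/\sqrt2$. Hence $K_1I_1+K_2I_{1/2}<0.4\,I_0$, while $\frac{m-3}{m-1}=0.5$.

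In both cases
\[
I_j^0\,\frac{F(\nu)}\Lambda\leq I_j^0-0.06\,\Delta I_{j-2}.
\]
As $p\geq\frac12\cos^2\phi$, the integral $I_{j-2}$ has a positive lower bound depending only on $m$. This proves Theorem~\ref{thm4} for $m\geq5$.

\qed

\section{Proof of $Q(4)$}

This case corresponds to $S^5$, and there is much less room. We must use the fact that $L$ decreases when the $\lambda_i$ are unequal.

\begin{lemma}\label{trade}
Let $\lambda_1\geq\cdots\geq\lambda_4\geq0$ have sum $4$, and let $L=\sigma_3(\lambda)/4$. If $0\leq\alpha\leq1/3$, $\beta\geq0$ and $\mu\geq1$, then
\begin{align}
\sqrt{L+\alpha\lambda_1\lambda_2\lambda_3}+\beta\sqrt{\lambda_1\lambda_2}
&\leq1+\frac\alpha2+\beta+\frac{17}{32}\alpha^2+\frac34\alpha\beta+\frac{\beta^2}2,\label{t1}\\
\mu\sqrt L+\beta\sqrt{\lambda_1\lambda_2}&\leq\mu+\beta+\frac{\beta^2}2.\label{t2}
\end{align}
\end{lemma}

{\bf Proof.} Write $\lambda_1+\lambda_2=2(1+\delta)$, $\lambda_3=1-\delta+\epsilon$ and $\lambda_4=1-\delta-\epsilon$, where $0\leq\delta\leq1$. Then $\lambda_1\lambda_2\leq(1+\delta)^2$. From $4L=\lambda_1\lambda_2(\lambda_3+\lambda_4)+\lambda_3\lambda_4(\lambda_1+\lambda_2)$ we get
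\[
L\leq1-\delta^2-\tfrac12(1+\delta)\epsilon^2.
\]
Thus the left side of~\eqref{t2} is at most $\mu+\beta+\beta\delta-\delta^2/2$, which proves~\eqref{t2}.

Since $\sqrt x\leq(1+x)/2$, the left side of~\eqref{t1} is at most
\[
1-\frac{\delta^2}2-\frac{(1+\delta)\epsilon^2}4+\frac\alpha2(1+\delta)^2(1-\delta+\epsilon)+\beta(1+\delta).
\]
The terms containing $\epsilon$ add up to at most $\frac14\alpha^2(1+\delta)^3$. Because $\alpha\leq1/3$,
\[
\frac\alpha2(1+\delta)^2(1-\delta)+\frac{\alpha^2}4(1+\delta)^3\leq\frac\alpha2+\frac{\alpha^2}4+\frac{3\alpha}4\delta.
\]
Finally, $(\frac34\alpha+\beta)\delta-\frac12\delta^2\leq\frac12(\frac34\alpha+\beta)^2$, and~\eqref{t1} follows.

\qed

\begin{lemma}\label{ints}
We have
\[
\Delta I_{-3/2}=I_{1/2},\qquad I_{-1}=\pi\Delta^{-1/2},\qquad I_{-1/2}\leq\pi\Delta^{-1/4},
\]
and
\[
I_{1/2}\leq2.222,\qquad I_{3/2}\leq\tfrac43-0.89\,\Delta.
\]
If $\Delta\leq0.1$, then moreover
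\[
I_{1/2}\leq2.139,\qquad I_{3/2}\leq\tfrac43-0.93\,\Delta.
\]
\end{lemma}

{\bf Proof.} The first identity is~\eqref{rec} with $j=1/2$, and the second is elementary. The estimate of $I_{-1/2}$ follows from $I_{-1/2}^2\leq\pi I_{-1}$. The binomial series gives
\[
I_j=\frac\pi{2^j}\sum_{l=0}^\infty\binom j{2l}\binom{2l}l\Big(\frac\kappa2\Big)^{2l}.
\]
For $j=1/2$ the terms with $l\geq1$ are nonpositive, so $I_{1/2}\leq\frac\pi{\sqrt2}(1-\kappa^2/16)$. This gives both bounds for $I_{1/2}$, since $\Delta\leq0.1$ means $\kappa^2\geq0.6$.

For $j=3/2$ we have $I_{3/2}=\frac\pi{2\sqrt2}\sum c_l\kappa^{2l}$, where every $c_l$ is positive and $c_0=1$, $c_1=\frac3{16}$, $c_2=\frac9{1024}$. At $\kappa=1$ the value is $4/3$. Hence
\[
\sum_{l\geq3}c_l=\frac{8\sqrt2}{3\pi}-c_0-c_1-c_2>0.00413.
\]
Using $1-\kappa^2=4\Delta$, we get
\[
\frac43-I_{3/2}\geq\sqrt2\,\pi\Delta\left(\frac3{16}+\frac9{1024}(1+\kappa^2)+0.00413\,(1+\kappa^2+\kappa^4)\right).
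\]
The bracket exceeds $0.2004$ for all $\kappa$, and exceeds $0.2096$ for $\kappa^2\geq0.6$. Since $\sqrt2\,\pi>4.4428$, the lemma follows.

\qed

{\bf Proof of Theorem~\ref{thm4} for $m=4$.} Now $I^0_{3/2}=4/3$ and $c=1225\pi/4096$. Thus $k<0.1501$, and
\[
k\pi<0.4716,\qquad k^2/2<0.01127,\qquad 1<\mu<1.0312.
\]
Also $\alpha=\Delta/(3p)\leq1/3$, so Lemma~\ref{trade} applies.

Suppose first that $\Delta\leq0.1$. By~\eqref{main1} and~\eqref{t1},
\[
\frac43\frac{F(\nu)}\Lambda\leq I_{3/2}+\frac\Delta6I_{1/2}+k\pi\Delta+\frac{17}{288}\Delta^2I_{-1/2}+\frac k4\Delta^2I_{-1}+\frac{k^2}2\Delta^2I_{-3/2}.
\]
By Lemma~\ref{ints}, the right side is at most
\[
\frac43+\Delta\left(-0.93+2.139\Big(\frac16+\frac{k^2}2\Big)+k\pi+\frac{17\pi}{288}\Delta^{3/4}+\frac{k\pi}4\Delta^{1/2}\right).
\]
The four positive terms in the bracket are less than $0.381$, $0.472$, $0.033$ and $0.038$, respectively. So the bracket is less than $-0.005$.

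Suppose next that $\Delta\geq0.1$. By~\eqref{main2}, \eqref{t2} and Lemma~\ref{ints},
\begin{align*}
\frac43\frac{F(\nu)}\Lambda&\leq\mu I_{3/2}+k\pi\Delta+\frac{k^2}2\Delta I_{1/2}\\
&\leq1.0312\Big(\frac43-0.89\,\Delta\Big)+(0.4716+0.0251)\Delta\\
&\leq\frac43+0.0416-0.421\,\Delta\ \leq\ \frac43-0.005\,\Delta.
\end{align*}
This completes the proof of Theorem~\ref{thm4}, and with it that of Theorem~\ref{thm3}.

\qed

\section{The equality cases}

We use two standard facts about flat chains modulo $2$ in a closed real analytic Riemannian manifold. Every homology class contains a cycle $Z$ of least mass~\cite{fl,fed}. Outside a closed singular set of Hausdorff dimension at most $n-2$, the support of such an $n$-cycle is a smooth minimal submanifold $\Sigma$, whose volume is the mass of $Z$~\cite{fed70}. By elliptic regularity, $\Sigma$ is real analytic.

{\bf Proof of Theorem~\ref{thm2}.} Let $Z$ have least mass in the nonzero class, and let $\Sigma$ be its regular part. By Lemma~\ref{meet} and the last assertion of Proposition~\ref{crofton}, $N_\Sigma\geq1$ almost everywhere. Proposition~\ref{crofton}, Theorem~\ref{thm3} and~\eqref{norm} give
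\[
1\leq K\int_\Sigma F(\nu_A)\,dA\leq K\Lambda\,\vol(\Sigma)=\frac{\vol(\Sigma)}{v_n}.
\]
Since the Pontryagin cycles belong to the class, they have least mass, and equality holds throughout. Consequently $N_\Sigma=1$ almost everywhere, and every normal space of $\Sigma$ is standard:
\[
\nu_A=\{e(A)\wedge z\mid z\perp e(A),\,v(A)\},
\]
with $e(A)$ in the column space of $A$. The line spanned by $v(A)$ is the common kernel of $\nu_A$, so it depends continuously on $A$. Put
\[
\mathcal P_A=P(A)\cup P(R_{v(A)}A).
\]
We claim that
\begin{equation}\label{pair}
A'\in\mathcal P_A\quad\text{or}\quad A\in\mathcal P_{A'}\qquad\text{for all }A,A'\in\Sigma.
\end{equation}

This is clear if $A-A'$ has rank at most $1$. Otherwise let $\Pi$ be the column space of $A-A'$. The frames $A$ and $A'$ have the same projection to $\Pi^\perp$, so their projections to $\Pi$ have the same Gram matrix. Hence $A'=OA$ for an orthogonal map $O$ which is the identity on $\Pi^\perp$. As $A-A'$ has rank $2$, $O$ is a nontrivial rotation of $\Pi$.

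For each unit vector $y\in\Pi$ we can write $O=R_{y'}R_y$, where $y'\in\Pi$ is obtained from $y$ by a fixed rotation and $[y']\neq[y]$. Then $R_yA=R_{y'}A'$. If $v(A)\in\Pi$, we take $y=v(A)$ and get $A'\in\mathcal P_A$. In the same way, $v(A')\in\Pi$ gives $A\in\mathcal P_{A'}$.

Suppose that neither vector lies in $\Pi$. Choose a unit vector $w\perp\Pi$ which is orthogonal to neither of them. The rotation $O$ fixes no nonzero vector in the column space of $A$ or of $A'$, again because $A-A'$ has rank $2$. So neither $e(A)$ nor $e(A')$ is orthogonal to $\Pi$, and we can choose $y$ with $\langle y,e(A)\rangle\neq0$ and $\langle y',e(A')\rangle\neq0$. By~\eqref{std} and~\eqref{jac}, the Jacobian of $\Phi_w$ at $(A,[y])$ is
\[
2^m|\langle y,e(A)\rangle|^{m-1}|\langle v(A),w\rangle|\neq0,
\]
and likewise at $(A',[y'])$. These two points have the same image. By the implicit function theorem, $N_\Sigma\geq2$ on an open subset of $V\times S^n$. This contradiction proves~\eqref{pair}.

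By~\eqref{pair} and Fubini's theorem, some Pontryagin cycle $P=P(A_0)$ meets $\Sigma$ in a set of positive measure. Since $P$ is algebraic and $\Sigma$ is analytic, $P$ contains a component $\Sigma_0$ of $\Sigma$. Remove the singular set of $Z$ from the connected manifold $P\setminus\{A_0\}$. The set removed has codimension at least $2$, so what remains is connected. In it, $\Sigma_0\setminus\{A_0\}$ is open and closed. Thus $P$ lies in the support of $Z$. The two cycles have the same mass, so $Z=P$.

\qed

{\bf Proof of Theorem~\ref{thm1}.} The graph of $\xi$ lies in the nonzero class. It is not a Pontryagin cycle, because it contains no fibre. So $\vol(\xi)>v_n$ by Theorem~\ref{thm2}.

It remains to approximate the singular field $x\mapsto R_{x-x_0}x_0'$ by smooth ones. This part of the problem was already understood in~\cite{ped}, and we include the short argument. Use an orthonormal frame near $x_0$ which is parallel along the geodesics from $x_0$. Parallel transport to $x=\exp_{x_0}z$ is the rotation $R_{x-x_0}R_z$. So in this frame the singular field has components $R_zx_0'$.

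The map $z\mapsto R_zx_0'$ from $S^{n-1}$ to itself is even, and $n$ is odd, so its degree is zero. Hence there is a smooth map $H:\R^n\to S^{n-1}$ with $H(z)=R_zx_0'$ for $|z|\geq1$. For small $\rho>0$, replace the singular field in the ball of radius $\rho$ about $x_0$ by the field with components $H(z/\rho)$. We obtain a smooth unit vector field $\xi_\rho$. In that ball $|\nabla\xi_\rho|\leq C/\rho$, and $\nabla\xi_\rho$ has rank at most $n-1$. The graph over the ball therefore has volume $O(\rho)$, and $\vol(\xi_\rho)\to v_n$ as $\rho\to0$.

\qed

\end{document}
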